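\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Span}{\mathsf{Span}}
\newcommand{\Look}{\mathsf{Lookahead}}

\title{Online Contention Resolution for Matroids\\ against Adaptive Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An online contention resolution scheme (OCRS) rounds a point of the matroid polytope while the elements arrive one at a time. Lee and Singla~\cite{LS18} obtained the optimal selectability $1/2$ when the arrival order is announced in advance, and asked whether it can be kept against an online or an almighty adversary. For general matroids, the best guarantee known against either of them has been the $1/4$ of Feldman, Svensson, and Zenklusen~\cite{FSZ16}.

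We give a $1/2$-OCRS against the online adversary for every matroid. This is optimal, and it extends to a $1/(k+1)$-OCRS for $k$-matchoids. Against the almighty adversary, where no scheme can exceed $1/e$, we improve $1/4$ to $0.3178$ with a greedy OCRS. Both matroid schemes run in polynomial time at an arbitrarily small loss.
\end{abstract}

\section{Introduction}

Let $x$ be a point in the polytope of a matroid, and let each element $i$ be \emph{active} independently with probability $x_i$. The active elements satisfy the rank constraints in expectation, but they need not form an independent set. A $c$-selectable contention resolution scheme~\cite{CVZ14} extracts an independent subset that contains each $i$ with probability at least $c\,x_i$. An online contention resolution scheme (OCRS)~\cite{FSZ16} has to do so while the elements are revealed one at a time. Such schemes are a standard rounding tool for prophet inequalities, posted pricing, and stochastic probing.

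Feldman, Svensson, and Zenklusen~\cite{FSZ16} designed a $1/4$-OCRS for matroids that works however the order is chosen. Lee and Singla~\cite{LS18} reached the optimal constant $1/2$ by showing that OCRSs are dual to ex-ante prophet inequalities. Their scheme, however, is computed from the arrival order, and they left open the following question:
\begin{quote}
\emph{Does every matroid have a $1/2$-OCRS when the order is chosen by an online or an almighty adversary?}
\end{quote}

There has been recent progress nearby. Aminian, Niazadeh, and Nuti~\cite{ANN26} introduced \emph{stationary} OCRSs, whose output distribution is the same for every order, and obtained a stationary $1/2$-OCRS for weakly Rayleigh matroids. Abdi, Banihashem, Hajiaghayi, and Mittal~\cite{ABHM26} proved a $1/2$ ex-ante prophet inequality against the almighty adversary, which bounds the total value but promises nothing to an individual element. Indeed, Livanos~\cite{Liv22} showed that a greedy OCRS cannot beat $1/e$ even in rank one. For general matroids, to our knowledge, $1/4$ has remained the best selectability once the order is hidden from the algorithm.

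We answer the question positively for the online adversary, and we improve on $1/4$ for the almighty adversary. The adversaries are defined in \S\ref{sec:model}, the results and proof ideas appear in \S\ref{sec:results}, and \S\ref{sec:related} discusses other work.

\subsection{Model}\label{sec:model}

Let $N$ be a set of $n$ elements and $\F\subseteq 2^N$ a downward-closed family. All downward-closed families in this paper contain $\emptyset$. The algorithm knows $\F$ and a vector $x\in(0,1]^N$; elements with $x_i=0$ are deleted beforehand. We write $R(x)$ for the random set of active elements, $S+i$ and $S-i$ for $S\cup\{i\}$ and $S\setminus\{i\}$, and $v(S)$ for $\sum_{i\in S}v_i$.

\begin{defn}[OCRS]
An OCRS learns whether an element is active when it arrives, and must then select or reject it for good. It may select only active elements, and the selected set must stay in $\F$. It is \emph{$c$-selectable} (a $c$-OCRS) against a class of adversaries if $\Pr[i\text{ is selected}]\ge c\,x_i$ for every $i\in N$ and every adversary in the class. The algorithm is not told which adversary it faces.
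\end{defn}

The \emph{online adversary} chooses each arrival after seeing the past: which earlier elements were active, which were selected, and all coins that the algorithm has tossed so far. A fixed but unknown order is a special case. The \emph{almighty adversary} knows $R(x)$ and all of the algorithm's coins from the start.

A \emph{greedy} OCRS~\cite{FSZ16} first draws a downward-closed family $\G\subseteq\F$, and then selects an active element whenever the selected set stays in $\G$. It is a \emph{greedy $c$-OCRS} if for every $i$,
\begin{equation}\label{eq:greedy}
\Pr\big[\,I+i\in\G\ \text{ for all } I\in\G \text{ with } I\subseteq R(x)\,\big]\ \ge\ c .
\end{equation}
The event in \eqref{eq:greedy} does not depend on whether $i$ is active, so such a scheme is $c$-selectable against the almighty adversary.

A matroid $\M$ with rank function $r$ has polytope $P_\M=\{z\ge0: z(S)\le r(S)\text{ for all }S\}$. A \emph{$k$-matchoid} is given by matroids $\M_h$ on sets $N_h\subseteq N$ such that each element lies in at most $k$ of the $N_h$. A set $A$ is feasible if $A\cap N_h$ is independent in $\M_h$ for every $h$. Intersections of $k$ matroids are examples. We use the following standard fact about a chain $\emptyset=L_0\subseteq L_1\subseteq\dots\subseteq L_m$: if $A_j$ is independent in the minor $(\M|L_j)/L_{j-1}$ for each $j$, then $\bigcup_j A_j$ is independent in $\M$.

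Our reduction starts from the following form of a prophet inequality, in which no arrival order appears.

\begin{defn}[Static prices]\label{def:static}
The pair $(\F,x)$ has \emph{$c$-approximate static prices} if for every $w\in\reals^N_{\ge0}$ there are a downward-closed family $\G\subseteq\F$ and a vector $p\in\reals^N$ such that
\begin{equation}\label{eq:static}
p(A)+\sum_{i\,:\,A+i\in\G}x_i(w_i-p_i)\ \ge\ c\sum_{i\in N}x_iw_i\qquad\text{for every }A\in\G .
\end{equation}
\end{defn}
Think of $w_i$ as the value of an active element. The first term is the revenue from selling $A$. The second is the expected utility of the elements that $A$ does not block, including those of $A$ itself.

\paragraph*{Example: Selecting one element}
Suppose that at most one element may be selected and $x(N)\le1$. Let $U$ be the set of elements not yet processed, including the current element $i$. If nothing has been selected and $i$ is active, select it with probability $1/(1+x(U))$. Then $i$ is passed over with probability $(1+x(U-i))/(1+x(U))$, so
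\[
\frac{\mathbf 1[\text{nothing has been selected}]}{1+x(U)}
\]
is a martingale, whichever element the online adversary sends next. By optional stopping, every $i$ is selected with probability $x_i/(1+x(N))\ge x_i/2$. When $x(N)=1$ this is the rule of Alaei~\cite{Ala14}. We will construct such martingales for every matroid.

\subsection{Results and Techniques}\label{sec:results}

Our main theorem says that knowing the order is of no use for worst-case matroids.

\begin{theorem}\label{thm:online}
For every matroid $\M$ and $x\in P_\M$, there is a $1/2$-OCRS against the online adversary. More generally, consider a $k$-matchoid, a number $b>0$, and a vector $x$ with $x|_{N_h}\in bP_{\M_h}$ for all $h$. There is a $\frac1{1+bk}$-OCRS against the online adversary, and the distribution of its output does not depend on the adversary.
\end{theorem}

In particular, the scheme is stationary, so the weakly Rayleigh hypothesis in~\cite{ANN26} is not needed. For $b=1$ the theorem matches the $\frac1{k+1}$ that MacRury, Nuti, and Vondr\'ak~\cite{MNV26} obtain for a known order. It rests on a reduction that holds for arbitrary constraints.

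\begin{theorem}\label{thm:reduction}
If $(\F,x)$ has $c$-approximate static prices, then it has a $c$-OCRS against the online adversary whose output distribution does not depend on the adversary.
\end{theorem}

For the almighty adversary, let $c_b$ be the solution in $(0,1)$ of
\begin{equation}\label{eq:cb}
b\,c\,\big(1+\ln(1/c)\big)=1-c .
\end{equation}
The left side increases from $0$ to $b$ on this interval, so $c_b$ exists, is unique, and exceeds $1-b$.

\begin{theorem}\label{thm:almighty}
For every matroid $\M$, every $b>0$, and $x\in bP_\M$, there is a greedy $c_b$-OCRS. In particular, for $x\in P_\M$ there is an OCRS with selectability $c_1>0.3178$ against the almighty adversary.
\end{theorem}

The bounds of~\cite{FSZ16} are $1-b$ and, after subsampling, $1/4$. For a single matroid given by an independence oracle, with $x$ rational, Theorems~\ref{thm:online} and~\ref{thm:almighty} are algorithmic: losing $\epsilon$ in selectability, the schemes run in expected time polynomial in the input size and $1/\epsilon$.

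\paragraph*{Optimality of the constants}
For matroids, Theorem~\ref{thm:online} is tight for every $b$, by the usual rank-one example. Let $x(N)=b$, and let the last element of a fixed order have $x_i=\delta$. A $c$-OCRS selects an earlier element with probability at least $c(b-\delta)$. Hence $c\le1-c(b-\delta)$, and $\delta\to0$ gives $c\le1/(1+b)$.

Against the almighty adversary, no scheme, greedy or not, guarantees more than $1/e\approx0.3679$ (see \S\ref{sec:upper}). So that half of Lee and Singla's question has a negative answer. We do not determine the optimal constant, which now lies in $[c_1,1/e]$. In \S\ref{sec:barrier} we show that schemes of the form used for Theorem~\ref{thm:almighty} cannot reach $1/e$.

\paragraph*{Our techniques}
The linear program in~\cite{LS18} has a variable for each deterministic algorithm and a constraint for each element. If the order is unknown, it needs a constraint for each \emph{pair} of an element and an adversary. The dual then lets the values depend on the adversary, and is no longer a prophet inequality. This obstacle is real, as the constants $1/2$ and $1/e$ for the almighty adversary show.

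We avoid it by allowing only algorithms that no online adversary can influence. For each downward-closed $\G$, one can produce online the distribution of $R(x)$ conditioned on lying in $\G$. These are the Gibbs distributions of~\cite{ANN26}. Their implementation maintains one hidden sample; we draw a new one at every step, which makes adaptivity harmless. Rather than look for one Gibbs distribution that serves all elements, we mix over $\G$. By duality, it is enough to find a good $\G$ for each value vector. The key observation is that the prices cancel when \eqref{eq:static} is averaged over the Gibbs distribution of $\G$. The prices we then need are those of Kalantarzadeh and Pashkovich~\cite{KP26} and of~\cite{MNV26}.

For the almighty adversary, Feldman et al.\ keep every element with probability $1/2$, and build a chain of sets by contracting elements that are too likely to be spanned. We retain the chain but give each element its own probability of being kept. It starts at $c$ and rises when the element is spanned too often. An element is contracted only after its probability has reached $1$. Both operations hurt the other elements, and we use a single potential function to show that the process stops before the whole matroid is contracted.

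\subsection{Further Related Work}\label{sec:related}

The split into revenue and utility in \eqref{eq:static} follows the matroid prophet inequality of Kleinberg and Weinberg~\cite{KW12}, and the use of LP duality for contention resolution goes back to Chekuri, Vondr\'ak, and Zenklusen~\cite{CVZ14}. Against the almighty adversary, Livanos~\cite{Liv22} attains $1/e$ for partition and transversal matroids, and Dinev and Weinberg~\cite{DW24} study uniform matroids. Feldman, Svensson, and Zenklusen~\cite{FSZ25} attain $1/4-\epsilon$ for all matroids from few samples of $R(x)$.

Keeping an element with probability inversely proportional to its chance of being available is a familiar device when the order is known; see, e.g., \cite{Ala14,Jia26}. The number $1/c_1\approx3.1462$ also occurs as the competitive ratio of a matroid secretary algorithm of Lin and Wang~\cite{LW26}, which followed Singla's proof of the matroid secretary conjecture~\cite{Sin26}. We do not use these two results.

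\section{OCRS from Static Prices}\label{sec:reduction}

This section proves Theorem~\ref{thm:reduction}. We attach an online algorithm to each downward-closed family, and then choose the family at random.

\subsection{An Algorithm for Each Family}

Fix a downward-closed $\G\subseteq\F$. If all $x_i<1$, let $\mu_\G$ be the distribution of $R(x)$ conditioned on $R(x)\in\G$. Otherwise, let $\mu_\G$ be the limit of this distribution for $(1-\delta)x$ as $\delta\downarrow0$. The limit exists because each probability is a bounded rational function of $\delta$. In both cases $\mu_\G$ is supported on $\G$ and
\[
(1-x_i)\,\mu_\G(T+i)=x_i\,\mu_\G(T)\qquad\text{whenever } i\notin T\text{ and }T+i\in\G .
\]
So for $S\sim\mu_\G$ and every $T\subseteq N-i$ we have $\Pr[S=T+i]=x_i\Pr[S-i=T,\ S+i\in\G]$, both sides being zero if $T+i\notin\G$. Summing over $T$, for every event $\mathcal E$ of positive probability that is determined by $S-i$,
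\begin{equation}\label{eq:gibbs}
\Pr[\,i\in S\mid\mathcal E\,]=x_i\cdot\Pr[\,S+i\in\G\mid\mathcal E\,].
\end{equation}
Define $a_i(\G):=\Pr_{S\sim\mu_\G}[S+i\in\G]$. By \eqref{eq:gibbs}, $\Pr[i\in S]=x_i\,a_i(\G)$.

\begin{defn}[The algorithm $\Look(\G)$]
When $i$ arrives, let $D$ be the set of earlier elements and $A\subseteq D$ the set selected so far. Using fresh coins, draw $S$ from $\mu_\G$ conditioned on $S\cap D=A$. Select $i$ if and only if it is active and $S+i\in\G$.
\end{defn}

Since $A\subseteq S$ and $\G$ is downward closed, the selected set stays in $\G$.

\begin{lemma}\label{lem:look}
Against every online adversary, $\Look(\G)$ is well defined with probability one, and its output has distribution $\mu_\G$. In particular, it selects $i$ with probability $x_i\,a_i(\G)$.
\end{lemma}
\begin{proof}
Let $D_s$ and $A_s$ be the sets of arrived and selected elements after $s$ steps, and let $\nu_s$ be $\mu_\G$ conditioned on $S\cap D_s=A_s$. Thus $\nu_0=\mu_\G$. Suppose that $\nu_s$ is well defined. Condition on the whole history, including the adversary's choice of the next element $i$. The element $i$ is still active with probability $x_i$, and the fresh sample is independent of this event. So $i$ is selected with probability
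\[
x_i\cdot\Pr_{S\sim\nu_s}[S+i\in\G]=\Pr_{S\sim\nu_s}[i\in S],
\]
where \eqref{eq:gibbs} applies because $i\notin D_s$. With this probability $\nu_{s+1}$ is $\nu_s$ conditioned on $i\in S$, and otherwise it is $\nu_s$ conditioned on $i\notin S$. Hence $\nu_{s+1}$ is almost surely well defined, and its conditional expectation is $\nu_s$. Finally, $\nu_n$ is the point mass at $A_n$, so $\Pr[A_n=T]=\E[\nu_n(T)]=\mu_\G(T)$ for every $T$.
\end{proof}

\subsection{Mixing the Families by LP Duality}

\begin{lemma}\label{lem:cancel}
If $\G$ and $p$ satisfy \eqref{eq:static} for $w$, then $\sum_i x_iw_i\,a_i(\G)\ge c\sum_ix_iw_i$.
\end{lemma}
\begin{proof}
For $A\sim\mu_\G$, the expectation of the left side of \eqref{eq:static} is
\[
\sum_i p_i\,x_i\,a_i(\G)+\sum_i x_i(w_i-p_i)\,a_i(\G)=\sum_ix_iw_i\,a_i(\G).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $\lambda$ range over distributions on the downward-closed subfamilies of $\F$, and $y$ over distributions on $N$. By LP duality,
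\[
\max_\lambda\ \min_{i}\ \sum_\G\lambda_\G\,a_i(\G)\ =\ \min_y\ \max_\G\ \sum_iy_i\,a_i(\G).
\]
Lemma~\ref{lem:cancel} with $w_i=y_i/x_i$ shows that the right side is at least $c$. Our scheme draws $\G$ from an optimal $\lambda$ and runs $\Look(\G)$. Lemma~\ref{lem:look} applies for each outcome $\G$, even if the adversary sees it. So the output has distribution $\sum_\G\lambda_\G\,\mu_\G$, and it contains $i$ with probability $x_i\sum_\G\lambda_\G\,a_i(\G)\ge c\,x_i$.
\end{proof}

\subsection{A Polynomial-Time Implementation}\label{sec:efficient}

Consider a single matroid with $x\in bP_\M$. Let $c=1/(1+b)$ and $0<\epsilon\le1/2$. By discarding each active element with probability $\epsilon$, we may assume that all $x_i\le1-\epsilon$. In \S\ref{sec:computing} we show that for rational $w>0$, a family $\G$ satisfying \eqref{eq:static} can be found in polynomial time, and that it is a matroid with an efficient independence oracle.

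We use the following sampler~\cite{ALOVV21,CGZZ23}. Given a matroid by an independence oracle, weights $\gamma_i>0$, and $\delta>0$, it returns an independent set whose distribution is within total variation distance $\delta$ of the one proportional to $\prod_{i\in S}\gamma_i$. Its expected running time is polynomial in the input size, $\max_i\gamma_i$, and $\log(1/\delta)$. With $\gamma_i=x_i/(1-x_i)\le1/\epsilon$ it samples from $\mu_\G$. After contracting $A$ and deleting $D\setminus A$, it samples the set $S\setminus A$ needed by $\Look(\G)$.

We find the mixture by multiplicative weights, in $T=\lceil\epsilon^{-2}\ln (2n)\rceil$ rounds. Start with the uniform distribution $y^1$. In round $s$, compute $\G_s$ for $w_i=y^s_i/x_i$, so that $\sum_iy_i^sa_i(\G_s)\ge c$. Estimate each $a_i(\G_s)$ by an empirical frequency $\hat a^s_i$, and let $y_i^{s+1}$ be proportional to $y_i^s(1-\epsilon\hat a_i^s)$. With polynomially many samples, all estimates are within $\epsilon$ with probability at least $1-\epsilon$. In that event, the standard regret bound~\cite{AHK12} gives for every $i$
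\[
\frac1T\sum_sa_i(\G_s)\ \ge\ \frac1T\sum_s\hat a_i^s-\epsilon\ \ge\ \frac1T\sum_s\sum_jy_j^s\,\hat a_j^s-3\epsilon\ \ge\ c-4\epsilon .
\]
Choose $s$ uniformly and run $\Look(\G_s)$ using the sampler with $\delta=\epsilon/n$. The output is always feasible. For each fixed outcome of $R(x)$, this run can be coupled with the exact one so that they differ with probability at most $\epsilon$. This costs element $i$ at most $\epsilon x_i$, so the selectability is $c-O(\epsilon)$.

\section{Static Prices for a Matchoid}\label{sec:prices}

Theorem~\ref{thm:online} follows from Theorem~\ref{thm:reduction} and the next statement.

\begin{theorem}\label{thm:prices}
Let $\F$ be a $k$-matchoid and let $x|_{N_h}\in bP_{\M_h}$ for all $h$. Then $(\F,x)$ has $\frac1{1+bk}$-approximate static prices.
\end{theorem}

The prices, the potential that defines them, and the charging argument below are those of MacRury, Nuti, and Vondr\'ak~\cite{MNV26}, who build on~\cite{KP26}. We give a complete proof in the form that Definition~\ref{def:static} requires.

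\subsection{Constructing the Prices}

Fix $w\ge0$, and let $r_h$ be the rank function of $\M_h$. Each matroid sets a price vector $p^h\in\reals_{\ge0}^{N_h}$. The total price and the utility of element $i$ are
\[
p_i:=\sum_{h\,:\,i\in N_h}p_i^h\qquad\text{and}\qquad u_i:=x_i\,(w_i-p_i)^+ .
\]
A \emph{level set} of a vector $v\ge0$ is a set $\{i:v_i\ge\tau\}$ with $\tau>0$. We have $v\cdot z=\int_0^\infty z(\{i:v_i\ge\tau\})\,d\tau$, and the greedy algorithm makes all level sets tight at once. Therefore $z\in P_{\M_h}$ maximizes $v\cdot z$ if and only if $z(L)=r_h(L)$ for every level set $L$ of $v$.

\begin{lemma}\label{lem:equil}
There are prices $p^h\ge0$ and points $z^h\in P_{\M_h}$ such that for every $h$:
\begin{enumerate}
\item[(a)] $p_i^hz_i^h=u_i$ for all $i\in N_h$;
\item[(b)] $z^h(L)=r_h(L)$ for every level set $L$ of $p^h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W=1+\max_iw_i$. For $p^h\in[0,W]^{N_h}$ and $z^h\in P_{\M_h}$, consider
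\[
\sum_h\sum_{i\in N_h}z_i^h\,(p_i^h)^2+\sum_{i\in N}x_i\big((w_i-p_i)^+\big)^2 .
\]
This function is continuous, convex in the prices, and linear in the $z^h$. By the minimax theorem it has a saddle point, at which the prices minimize and the $z^h$ maximize. Squaring the entries of $p^h$ does not change its level sets, so the optimality of $z^h$ gives (b).

The derivative with respect to $p_i^h$ is $2(p_i^hz_i^h-u_i)$. It vanishes if $0<p_i^h<W$. If $p_i^h=0$, it is nonnegative, which forces $u_i=0$. If $p_i^h=W$, it is nonpositive and $u_i=0$, which forces $p_i^hz_i^h=0$. So (a) holds in every case.
\end{proof}

Let $\tau_{h,1}>\tau_{h,2}>\cdots$ be the distinct positive entries of $p^h$. Put $L_{h,j}=\{i\in N_h:p_i^h\ge\tau_{h,j}\}$ and $L_{h,0}=\emptyset$, and define
\[
\M_{h,j}:=(\M_h|L_{h,j})/L_{h,j-1},\qquad A_{h,j}:=A\cap(L_{h,j}\setminus L_{h,j-1})\quad\text{for }A\subseteq N .
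\]
Let $N^+=\{i:u_i>0\}$. Our family is
\[
\G:=\{A\subseteq N^+ : A_{h,j}\text{ is independent in }\M_{h,j}\text{ for all }h,j\}.
\]
By (a), every element of $N^+\cap N_h$ has $p_i^h>0$. So for $A\in\G$ the set $A\cap N_h=\bigcup_jA_{h,j}$ is independent in $\M_h$, and $\G\subseteq\F$.

\subsection{Revenue and Utility}

The first lemma says that the revenue pays for all blocked utility. The second compares the total utility with the ex-ante value.

\begin{lemma}\label{lem:blocked}
Let $A\in\G$ and $B=\{i\in N^+:A+i\notin\G\}$. Then $u(B)\le p(A)$.
\end{lemma}
\begin{proof}
Let $C_{h,j}$ be the span of $A_{h,j}$ in $\M_{h,j}$. Each element of $B$ lies in some $C_{h,j}$. Since $z^h\in P_{\M_h}$ and $z^h(L_{h,j-1})=r_h(L_{h,j-1})$,
\[
z^h(C_{h,j})\ \le\ r_h(C_{h,j}\cup L_{h,j-1})-r_h(L_{h,j-1})\ =\ |A_{h,j}| .
\]
By (a), $u(C_{h,j})=\tau_{h,j}\,z^h(C_{h,j})\le\tau_{h,j}|A_{h,j}|=p^h(A_{h,j})$. Now sum over $h$ and $j$.
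\end{proof}

\begin{lemma}\label{lem:exante}
$\sum_ix_iw_i\le(1+bk)\,u(N)$.
\end{lemma}
\begin{proof}
By (b), $z^h$ maximizes $p^h\cdot z$ over $P_{\M_h}$. Hence $p^h\cdot x|_{N_h}\le b\,p^h\cdot z^h=b\,u(N_h)$. Since $x_iw_i\le u_i+x_ip_i$,
\[
\sum_ix_iw_i\ \le\ u(N)+b\sum_hu(N_h)\ \le\ (1+bk)\,u(N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prices}]
Let $A\in\G$. We have $A+i\in\G$ exactly when $i\in N^+\setminus B$, and then $x_i(w_i-p_i)=u_i$. So the left side of \eqref{eq:static} equals $p(A)+u(N)-u(B)$. By Lemmas~\ref{lem:blocked} and~\ref{lem:exante}, this is at least $u(N)\ge\frac1{1+bk}\sum_ix_iw_i$.
\end{proof}

\subsection{Computing the Prices for a Matroid}\label{sec:computing}

Let $w>0$ and $x$ be rational. Apply the decomposition algorithm of~\cite{ABHM26} to values that equal $w_i$ with probability $x_i$ and $0$ otherwise. In polynomial time it returns a chain $\emptyset=F_0\subsetneq\dots\subsetneq F_m=N$ and thresholds $\tau_1\ge\dots\ge\tau_m\ge0$ such that
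\[
\sum_{i\in S}x_i(w_i-\tau_j)^+\le\tau_j\big(r(S\cup F_{j-1})-r(F_{j-1})\big)\qquad\text{for all }S\subseteq F_j\setminus F_{j-1},
\]
with equality for $S=F_j\setminus F_{j-1}$. As $w>0$, the thresholds are positive. For $i\in F_j\setminus F_{j-1}$, set $p_i=\tau_j$ and $z_i=u_i/\tau_j$. Then $z$ restricts to a fractional base of each minor $(\M|F_j)/F_{j-1}$, so $p$ and $z$ satisfy Lemma~\ref{lem:equil}. The resulting $\G$ is a direct sum of minors of $\M$, with the elements outside $N^+$ as loops. This is what \S\ref{sec:efficient} needs.

\section{A Greedy OCRS for the Almighty Adversary}\label{sec:almighty}

This section proves Theorem~\ref{thm:almighty}. Fix a matroid $\M$ and $x\in bP_\M$, and write $c=c_b$.

\subsection{Notation}

For $t\in[0,1]^N$, let $R_t$ contain each $i$ independently with probability $t_ix_i$. This is what remains of $R(x)$ if each $i$ is kept with probability $t_i$. For $C\subseteq N$, define
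\[
f(t,C):=\E\big[r(R_t\cup C)\big]\qquad\text{and}\qquad q_i(t,C):=\Pr\big[i\notin\Span\big((R_t-i)\cup C\big)\big].
\]
The number $q_i(t,C)$ does not depend on $t_i$. Conditioning on $R_t-i$ gives
\begin{equation}\label{eq:marginal}
\frac{\partial f}{\partial t_i}(t,C)=x_i\,q_i(t,C)\qquad\text{and}\qquad f(t,C+i)-f(t,C)=(1-t_ix_i)\,q_i(t,C).
\end{equation}

\subsection{Finding One Layer}

\begin{lemma}\label{lem:layer}
If $N\ne\emptyset$, there are a flat $C\subsetneq N$ and $t\in[c,1]^N$ such that $t_i\,q_i(t,C)\ge c$ for every $i\in N\setminus C$.
\end{lemma}

For $t\in[c,1]^N$ and $C\subseteq N$, we use the potential
\[
\Phi(t,C):=f(t,C)-c\cdot r(C)+c\sum_{i\in N}x_i\ln(1/t_i).
\]
The next two claims show that an element violating the lemma lets us decrease $\Phi$, and that decreasing $\Phi$ from its starting value never leads to a spanning set $C$.

\begin{claim}\label{claim:move}
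Suppose that $i\notin\Span(C)$ and $t_i\,q_i(t,C)<c$.
\begin{enumerate}
\item[(i)] If $t_i<1$, then raising $t_i$ to any $t'\in(t_i,1]$ with $t'q_i(t,C)\le c$ strictly decreases $\Phi$.
\item[(ii)] If $t_i=1$, then adding $i$ to $C$ strictly decreases $\Phi$.
\end{enumerate}
\end{claim}
\begin{proof}
By \eqref{eq:marginal}, the derivative of $\Phi$ in coordinate $i$ at the value $s$ is $x_i(q_i(t,C)-c/s)$. It is negative for $t_i\le s<t'$, which proves (i). In (ii) we have $q_i(t,C)<c$. Adding $i$ increases $r(C)$ by one, and by \eqref{eq:marginal} it increases $f$ by at most $q_i(t,C)$.
\end{proof}

\begin{claim}\label{claim:ends}
Let $t^0=(c,\dots,c)$. If $\Span(C)=N$, then $\Phi(t,C)\ge\Phi(t^0,\emptyset)$ for every $t\in[c,1]^N$.
\end{claim}
\begin{proof}
Here $f(t,C)=r(C)=r(N)$ and the logarithms are nonnegative, so $\Phi(t,C)\ge(1-c)\,r(N)$. On the other hand, $f(t^0,\emptyset)\le\E|R_{t^0}|=c\,x(N)$ and $x(N)\le b\,r(N)$. By \eqref{eq:cb},
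\[
\Phi(t^0,\emptyset)\ \le\ c\big(1+\ln(1/c)\big)\,x(N)\ \le\ (1-c)\,r(N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
By compactness $\Phi$ has a minimizer $(t,C)$; choose $(t^0,\emptyset)$ if it is one. Then $\Span(C)\ne N$. For $(t^0,\emptyset)$ this holds because $x>0$ rules out loops, and otherwise it follows from Claim~\ref{claim:ends}. By Claim~\ref{claim:move}, every $i\notin\Span(C)$ satisfies $t_i\,q_i(t,C)\ge c$. Replacing $C$ by $\Span(C)$ changes no $q_i$.
\end{proof}

\subsection{The Scheme}\label{sec:scheme}

\begin{proof}[Proof of Theorem~\ref{thm:almighty}]
Let $C_0=N$. While $C_j\ne\emptyset$, apply Lemma~\ref{lem:layer} to $\M|C_j$ and $x|_{C_j}\in bP_{\M|C_j}$, obtaining a flat $C_{j+1}\subsetneq C_j$ and a vector $t^{(j)}$. The layers $Y_j=C_j\setminus C_{j+1}$ partition $N$. Form a random set $K$ by including each $i\in Y_j$ independently with probability $t_i^{(j)}$, and let
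\[
\G:=\{A\subseteq K : A\cap Y_j\text{ is independent in }(\M|C_j)/C_{j+1}\text{ for every }j\}.
\]
This family is downward closed, and its members are independent in $\M$.

Fix $i\in Y_j$. The event in \eqref{eq:greedy} occurs whenever
\[
i\in K\qquad\text{and}\qquad i\notin\Span\Big(\big((R(x)\cap K\cap Y_j)-i\big)\cup C_{j+1}\Big).
\]
These two conditions are independent. The first has probability $t_i^{(j)}$. The second has probability $q_i(t^{(j)},C_{j+1})$, computed in $\M|C_j$, since sampled elements inside $C_{j+1}$ do not affect the span. By Lemma~\ref{lem:layer}, the product is at least $c$.
\end{proof}

\subsection{Finding the Layers Efficiently}

There is no need to minimize $\Phi$. Start from $(t^0,\emptyset)$, and in each step estimate every $q_i(t,C)$ by a number $\hat q_i$ from fresh samples. Look for $i\notin\Span(C)$ with $t_i\hat q_i<c-2\epsilon$, and stop if there is none. If $t_i<1$, raise it to $\min\{1,t_i+\epsilon\}$. If $t_i=1$, add $i$ to $C$. There are $O(n/\epsilon)$ steps per layer and at most $n$ layers. So polynomially many samples make all estimates accurate to within $\epsilon$, with probability at least $1-\epsilon$.

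In that event, each chosen element has $(t_i+\epsilon)\,q_i(t,C)<c$, so each step strictly decreases $\Phi$ by Claim~\ref{claim:move}. By Claim~\ref{claim:ends}, $C$ never spans, and at the end $t_i\,q_i(t,C)\ge c-3\epsilon$ for all $i\notin\Span(C)$. If inaccurate estimates ever make $C$ span, we use $\G=\{\emptyset\}$. The result is a greedy $(c-4\epsilon)$-OCRS.

\appendix
\section{Limiting Examples}

\subsection{The Bound $1/e$ in Rank One}\label{sec:upper}

Livanos~\cite{Liv22} proves this bound for greedy schemes. For completeness, we check it for arbitrary schemes.

\begin{theorem}
For the rank-one matroid on $n$ elements with $x_i=1/n$, every $c$-OCRS against the almighty adversary has $c\le(1-1/n)^{n-1}$. This bound tends to $1/e$.
\end{theorem}
\begin{proof}
Given the algorithm's coins, let $K$ be the set of elements that it would select if they were active and came first. The adversary that targets $i$ starts with an active element of $K-i$ if there is one, and starts with $i$ otherwise. Therefore $c\le\E\big[\mathbf 1[i\in K]\,(1-1/n)^{|K|-1}\big]$. Averaging over $i$ gives $c\le\E\big[\frac{|K|}n(1-1/n)^{|K|-1}\big]$. The quantity inside is nondecreasing in $|K|\in\{0,\dots,n\}$.
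\end{proof}

\subsection{A Fixed Chain Does Not Reach $1/e$}\label{sec:barrier}

A \emph{chain scheme} is a greedy OCRS of the form used in \S\ref{sec:scheme}, with an arbitrary fixed chain and arbitrary fixed probabilities of keeping the elements independently.

\begin{theorem}
There are a graphic matroid $\M$, a point $x\in P_\M$, and $\eta>0$ such that no chain scheme is $(1/e-\eta)$-selectable against the almighty adversary.
\end{theorem}
\begin{proof}
Take the complete bipartite graph $K_{2,m}$, replace each edge by $\ell$ parallel copies, and let $x_i=(m+1)/(2m\ell)$. The automorphisms act transitively on the edges. So $x$ is the average of the images of a spanning tree, and $x\in P_\M$.

Call $(t,C)$ \emph{good} if $t_i=1$ for $i\in C$ and $t_i\,q_i(t,C)\ge c$ for $i\notin C$. The outermost layer of a $c$-selectable chain scheme gives a good pair with $C\ne N$, because the adversary can send any given element last. Since $q_i$ is nonincreasing in both arguments, two good pairs $(t,C)$ and $(t',C')$ give a good pair $(\min\{t,t'\},C\cap C')$. Combining all images of one pair under automorphisms, we get a good pair with $C=\emptyset$ and $t=(\theta,\dots,\theta)$.

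Put $s=\theta(m+1)/m$ and $\rho=(1-e^{-s/2})^2$. As $\ell\to\infty$, the set $R_t$ misses a given parallel class with probability tending to $e^{-s/2}$, and meets both classes at a given vertex of degree $2\ell$ with probability tending to $\rho$. Hence, uniformly in $\theta$, the product $\theta\,q_i(t,\emptyset)$ tends to
\[
\frac m{m+1}\Big(se^{-s}+se^{-s/2}(1-e^{-s/2})(1-\rho)^{m-1}\Big)\ \le\ \frac m{m+1}\Big(se^{-s}+2\rho(1-\rho)^{m-1}\Big),
\]
where we used $ye^{-y}\le1-e^{-y}$ with $y=s/2$. For $s\le1/2$, the last bracket is at most $0.31+2/m$. For $s\ge1/2$ we have $\rho\ge0.04$, so it is at most $1/e+2\cdot0.96^{m-1}$. Fix $m$ so large that both bounds are below $(1+\frac1{2m})/e$. The limit is then at most $\frac{2m+1}{2m+2}\cdot\frac1e$ for all $\theta$, and a sufficiently large $\ell$ completes the proof.
\end{proof}

\end{document}
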